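\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tra}{{}^t}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{A short proof of the Roth-type theorem\\ for values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fischler and Rivoal proved that the value at a rational point of an $E$-function in $\Q[[z]]$ is either rational or of irrationality exponent~2. We give a short self-contained proof, which needs no $E$-operators, no theorem of Beukers and no non-degeneracy statement. Instead of showing that the zero estimate meets no obstruction, we run Siegel's method inside the obstruction. The same proof gives a linear independence measure with optimal exponent for any number of such values.
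\end{abstract}

\section{Introduction}

By Roth's theorem \cite{roth}, every real algebraic irrational number $\xi$ has irrationality exponent~2: for each $\eps>0$, the quantity $q^{2+\eps}|\xi-p/q|$ stays bounded away from zero as $p/q$ runs through the rationals. No irrational number has a smaller exponent. The same property is classical for $e$, and is the subject of recent preprints for $\pi$ \cite{openai} and for logarithms of rational numbers \cite{ljz}. We are concerned here with values of Siegel's $E$-functions \cite{siegel}. Only those with rational coefficients will occur.

\begin{defi}\label{defE}
A series $f(z)=\sum_{k\ge0}\alpha_kz^k/k!\in\Q[[z]]$ is called an $E$-function when the following conditions hold.

\smallskip

\noindent $(i)$ The series $f,f',f'',\ldots$ span a finite-dimensional vector space over $\Q(z)$.

\smallskip

\noindent $(ii)$ For every $\eps>0$ and all large $k$, both $|\alpha_k|$ and the least common denominator of $\alpha_0,\ldots,\alpha_k$ are at most $k!^{\eps}$.
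\end{defi}

This is Siegel's original notion. It includes the $E$-functions in the strict sense, for which $k!^\eps$ is replaced by $C^{k+1}$. Allowing differential equations over $\overline{\Q}(z)$ in $(i)$ would change nothing, as one sees by decomposing their coefficients on a basis of $\overline\Q$ over $\Q$. It follows at once from the definition that $E$-functions are entire, and that they are preserved by sums, differentiation, multiplication by elements of $\Q[z]$, and the substitutions $z\mapsto rz$ with $r\in\Q$.

Our aim is a simple proof of the following theorem of Fischler and Rivoal \cite[Theorem~1 and \S4.4]{FR}.

\begin{theo}\label{thmain}
Let $f\in\Q[[z]]$ be an $E$-function, and $r$ a rational number such that $f(r)\notin\Q$. For every $\eps>0$ there is a constant $c=c(f,r,\eps)>0$ such that
$$
\Big|f(r)-\frac pq\Big|\ge\frac{c}{q^{2+\eps}}\qquad\mbox{for all integers $p$ and $q\ge1$.}
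$$
\end{theo}

It costs nothing more to treat several values at once. We write $\|x\|$ for the maximum norm on $\R^n$, and $x\cdot\xi$ for the usual scalar product.

\begin{theo}\label{thlin}
Let $\xi_1,\ldots,\xi_n$ be values at rational points of $E$-functions in $\Q[[z]]$, and assume that they are linearly independent over $\Q$. For every $\eps>0$ there is a constant $c>0$ such that
$$
|h_1\xi_1+\cdots+h_n\xi_n|\ge c\,\|h\|^{-(n-1)-\eps}\qquad\mbox{for all } h\in\Z^n\setminus\{0\}.
$$
\end{theo}

Theorem~\ref{thmain} follows on taking $\xi=(1,f(r))$ and $h=(-p,q)$. Indeed, we may assume that $|f(r)-p/q|\le1$, and then $\|h\|\le(1+|f(r)|)\,q$.

\medskip

Shidlovskii obtained Theorem~\ref{thlin} for the values, at a non-zero ordinary point, of $n$ functions which are linearly independent over $\Q(z)$ and form a solution of a differential system of size $n$ \cite[Chapter~11]{shid}. The difficulty is to obtain an exponent that does not depend on the size of the system. For this purpose Chudnovsky \cite{chud} used graded Pad\'e approximants. He announced Theorem~\ref{thmain} together with a linear independence measure, but his zero estimate was incomplete. Zudilin \cite{zud} supplied one under extra hypotheses, mainly of algebraic independence. Fischler and Rivoal reached the general case of Theorem~\ref{thmain} by combining Zudilin's estimates with Andr\'e's theory of $E$-operators \cite{andre}, Beukers' theorems on desingularization and linear independence \cite{beukers}, the extension of these results to Siegel's definition \cite{lepetit}, and the multiplicity estimate of \cite{FRG}. The core of their proof is a non-degeneracy theorem \cite[\S5]{FR}, which excludes every subspace that could obstruct the zero estimate. We know of no earlier complete proof of Theorem~\ref{thlin}.

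\medskip

None of these results is used below. We keep Chudnovsky's idea of working with polynomials in solutions of the adjoint differential system, and make two changes.

The first is to use a \emph{single} solution $(a_1,\ldots,a_m)$ of the adjoint system, instead of the general one. It is chosen so that $\sum_i f^{(i-1)}a_i$ is the constant $f(r)$. The approximants then lie in a differential module which embeds in the space of series $y_1+f(r)y_2$ with $y_1,y_2\in\Q((z-r))$. Thus \emph{every} non-zero submodule produces linear forms in $1$ and $f(r)$.

The second change is made possible by the first. An obstruction to the zero estimate is a submodule in which the ratio of unknowns to equations is at least as favorable as in the whole module. So there is no need to exclude it. We move to a smallest such submodule, where no obstruction is left, and construct the approximants there.

Several ingredients are borrowed. Passing to a stable subobject is the Harder--Narasimhan device, used in Diophantine approximation by Faltings and W\"ustholz \cite{fw}; the non-degeneracy condition of \cite[\S3.3]{FR} is itself a stability condition. Comparing the spans of the monomials of degrees $N$ and $N+1$ is familiar from Shidlovskii's work and from functional analogues of Roth's theorem \cite{cc,steinmetz}. Proposition~\ref{propshid} is a variant of the multiplicity estimates of \cite{bertrand,FRG}, and we prove it by Shidlovskii's original argument. Lemma~\ref{lemL} rests on a special case of Andr\'e's theorem on apparent singularities \cite{andre}, which we reprove in a few lines. That Siegel's method gives Andr\'e's theorem, if higher derivatives at the singular point are used, was shown by Adamczewski and Faverjon \cite[\S4]{af}.

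Fischler and Rivoal remark that their constant $c$ could in principle be computed. This is not part of the statement of their theorem, and we do not address it.

\medskip

Notation and elementary facts are collected in \S\ref{secprereq}. We prove the zero estimate in \S\ref{secshid}, and construct small linear forms from an arbitrary module in \S\ref{secforms}. In \S\ref{secproof} we choose the module and deduce Theorem~\ref{thlin}.

\section{Prerequisites}\label{secprereq}

Replacing $f(z)$ with $f(rz)$, we need only consider values at $z=1$. We put $t=z-1$, and view $\Q(z)$ as a subfield of both $\Q((z))$ and $\Q((t))$. The order of a Laurent series in $z$ is denoted by $\ord_0$, and that of a Laurent series in $t$ by $\ord_1$. Series in $t$ are treated formally.

\subsection{Three elementary facts}

The first is Siegel's lemma \cite[Lemma~2.9.1]{bg}: a system of $m$ homogeneous linear equations in $n>m$ unknowns, with integer coefficients of absolute value at most $B\ge1$, has a non-zero integer solution of norm at most $(nB)^{m/(n-m)}$.

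The second follows from Cramer's rule, since a non-zero integer determinant has absolute value at least 1. If $x_1,\ldots,x_n\in\Z^n$ are linearly independent and $\xi\in\R^n$, then
\begin{equation}\label{eqcramer}
\|\xi\|\le(n-1)!\,\sum_{i=1}^n|x_i\cdot\xi|\prod_{j\ne i}\|x_j\|.
\end{equation}

The third concerns \emph{holonomic} series, that is, those which satisfy a non-zero homogeneous linear differential equation over $\Q(z)$.

\begin{lem}\label{lemhol}
Let $y=\sum_{k\ge0}y_kt^k\in\R[[t]]$ be holonomic. Then the $y_k$ span a finite-dimensional vector space over $\Q$. If they are all rational, there is a constant $c_0$ such that, for every $J\ge2$, the absolute values of $y_0,\ldots,y_J$ and their least common denominator are at most $J^{c_0J}$.
\end{lem}

\begin{proof}
For $k$ at least equal to some $k_0\ge2$, the differential equation gives a recurrence
$$
\varphi_0(k)y_k=\varphi_1(k)y_{k-1}+\cdots+\varphi_m(k)y_{k-m},
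$$
where the $\varphi_i$ are polynomials with integer coefficients and $\varphi_0(k)\neq0$. This proves the first assertion. Since $|\varphi_0(k)|\ge1$, it also gives $|y_k|\le k^{O(1)}\max_{i<k}|y_i|$. In the rational case, a fixed multiple of $\prod_{k=k_0}^J|\varphi_0(k)|$ is a common denominator of $y_0,\ldots,y_J$.
\end{proof}

\subsection{Modules and their slopes}\label{ssecmod}

Let $\calE\subset\Q((z))$ be the $\Q(z)$-vector space spanned by the $E$-functions. Each of its elements is an $E$-function divided by a polynomial, so it has a Laurent expansion at $z=1$, which lies in $\R((t))$. All tensor products are taken over $\Q(z)$. The space $\calE\otimes\Q((t))$ carries the derivation $(g\otimes y)'=g'\otimes y+g\otimes y'$. Expanding $g$ at $z=1$ and multiplying by $y$ defines a map
$$
\pi:\calE\otimes\Q((t))\longrightarrow\R((t)),\qquad g\otimes y\longmapsto gy,
$$
which is $\Q((t))$-linear and commutes with differentiation.

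By a \emph{module} we mean a non-zero finite-dimensional $\Q(z)$-subspace of $\Q((t))$, or of $\calE\otimes\Q((t))$, which is closed under differentiation. Its dimension is always taken over $\Q(z)$.

Let $S\subset\Q((t))$ be a module. We fix a basis $s_1,\ldots,s_e$ of $S$, and multiply it by a power of $t$ so that $s_j\in\Q[[t]]$. The $s_j$ are holonomic. Every $R\in\calE\otimes S$ can be written uniquely as
$$
R=R_1\otimes s_1+\cdots+R_e\otimes s_e\qquad\mbox{with } R_j\in\calE.
$$
We call the $R_j$ the \emph{coordinates} of $R$, and put $\ord_0R=\min_j\ord_0R_j$.

\begin{defi}
Let $W\subset\calE\otimes S$ be a module. Its \emph{rank} $\rk W$ is the dimension of the $\Q((z))$-subspace of $\Q((z))^e$ spanned by the coordinate vectors of its elements. Its \emph{slope} is
$$
\mu(W)=\frac{\dim W}{\rk W}.
$$
\end{defi}

Clearly $1\le\rk W\le\min(\dim W,\dim S)$. The slope has the following meaning. A combination of basis elements of $W$ with polynomial coefficients of degree $M$ involves about $M\dim W$ unknowns, and making it vanish to order $K$ at $0$ takes about $K\rk W$ equations. So one can reach $K\approx\mu(W)M$. The classical setting of Siegel and Shidlovskii is $S=\Q(z)$, where the rank is 1.

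\section{A version of Shidlovskii's lemma}\label{secshid}

This section contains the only zero estimate we need.

Let $W\subset\calE\otimes S$ be a module of dimension $d$. We choose a basis $w_1,\ldots,w_d$ whose coordinates are $E$-functions, and write
$$
w_i=\sum_{j=1}^e g_{i,j}\otimes s_j,\qquad G=(g_{i,j}).
$$
The matrix $G$ has rank $\rk W$. The column $w=\tra(w_1,\ldots,w_d)$ satisfies $w'=Aw$ for some $A\in M_d(\Q(z))$. We fix a non-zero $T\in\Q[z]$ such that
$$
T(0)=T(1)=0,\qquad Tw_i'\in\sum_k\Q[z]\,w_k,\qquad Ts_j'\in\sum_k\Q[z]\,s_k
$$
for all $i,j$, and we put $D=T\,\frac{{\rm d}}{{\rm d}z}$. This operator decreases neither $\ord_0$ on $\calE\otimes S$ nor $\ord_1$ on $\Q((t))$.

Consider a non-zero element $R=\sum_iP_iw_i$, where the $P_i\in\Q[z]$ have degree at most $M$. Let $U\subset W$ be the module spanned by $R$ and its derivatives, and let $u=\dim U$. Then $R,DR,\ldots,D^{u-1}R$ is a basis of $U$. Writing
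$$
D^kR=\sum_{i=1}^dP_{k,i}\,w_i,
$$
we obtain a matrix $\bP=(P_{k,i})_{0\le k<u,\,1\le i\le d}$ of rank $u$ with entries in $\Q[z]$. Let $\Delta$ be a non-zero $u\times u$ minor of $\bP$.

\begin{prop}\label{propshid}
There is a constant $c_1>0$, independent of $M$ and $R$, such that
$$
(\rk U)(\ord_0R)-c_1\le\ord_0\Delta\le\deg\Delta\le M\dim U+c_1.
$$
\end{prop}

\begin{proof}
Each application of $D$ raises the degrees by a bounded amount, so only the first inequality needs a proof. Let $\bP_0$ be the submatrix of $\bP$ with determinant $\Delta$, and put $Q=\bP_0^{-1}\bP$. The entries of $Qw$ form a basis of $U$. Since $Q$ contains an identity block, one of its maximal minors is $1$, and each of its non-zero entries is a maximal minor up to sign.

\smallskip

We first bound the degrees of the entries of $Q$. Fix a disk containing no pole of $A$, and on it an invertible holomorphic matrix $Y$ with $Y'=AY$. Let $\Phi$ be the $\C$-span of the minors, of all sizes, of $Y^{-1}$. As $\Phi$ has finite dimension, its $\C(z)$-span has a basis in which all elements of $\Phi$ have polynomial components, of degree at most some $c_2$. None of these choices involves $R$.

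Since $U$ is a module, we have $(Qw)'=BQw$ for some $B\in M_u(\Q(z))$. This means that $Q'+QA=BQ$, so $(QY)'=B(QY)$. On a smaller disk we therefore have $Q=ZCY^{-1}$, where $Z$ is an invertible solution of $Z'=BZ$ and $C$ is a constant matrix. Put $\phi=1/\det Z$. By the Cauchy--Binet formula, the product of $\phi$ with any maximal minor of $Q$ lies in $\Phi$. Hence $\phi$ and all entries of $\phi Q$ lie in $\Phi$. Let $b\in\C[z]$ be a non-zero component of $\phi$ in the basis chosen above. Taking the same component of the entries of $\phi Q$, we see that the entries of $bQ$ are polynomials of degree at most $c_2$.

\smallskip

Now let $\rho=\rk U$. This is the rank of $QG$, so $QG$ has a non-zero $\rho\times\rho$ minor $\gamma$. By the Cauchy--Binet formula for $(bQ)G$, the series $b^\rho\gamma$ is a combination of minors of $G$ whose coefficients are polynomials of degree at most $c_2d$. Such combinations form a finite-dimensional $\C$-subspace of $\C[[z]]$, independent of $R$. Its non-zero elements have only finitely many different orders, because series of distinct orders are linearly independent. Hence
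$$
\ord_0\gamma\le\ord_0(b^\rho\gamma)\le c_3,
$$
with $c_3$ independent of $R$.

\smallskip

Finally, form a $u\times u$ matrix $\Gamma$ from the $\rho$ columns of $QG$ involved in $\gamma$, and the $u-\rho$ standard unit vectors indexed by the rows not involved in $\gamma$. Then $\det\Gamma=\pm\gamma$. In the product $\bP_0\Gamma$, there are $\rho$ columns taken from $\bP G$. Their entries are coordinates of the $D^kR$, so they have order at least $\ord_0R$. The other columns have polynomial entries. Taking determinants, we get $\ord_0\Delta+c_3\ge\rho\,\ord_0R$.
\end{proof}

\section{Construction of small linear forms}\label{secforms}

In this section we carry out Siegel's method in an arbitrary module. The outcome is the following statement, which will be applied twice.

\begin{prop}\label{propforms}
Let $\xi_1,\ldots,\xi_n$ be real numbers, linearly independent over $\Q$. Let $W\subset\calE\otimes S$ be a module of slope $\mu$, such that $\pi$ is injective on $W$ and
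$$
\pi(W)\subset\xi_1\Q((t))+\cdots+\xi_n\Q((t)).
$$
Then, for every $\eps>0$ and all sufficiently large real $X$, the vectors $x\in\Z^n$ such that
\begin{equation}\label{eqsmall}
\|x\|\le X^{1+\eps}\quad\mbox{ and }\quad|x\cdot\xi|\le X^{1-\mu+\eps}
\end{equation}
span a subspace of $\Q^n$ of dimension at least $\mu$. In particular, $n\ge\mu$.
\end{prop}

\subsection{Setting and parameters}

Among the modules contained in $W$ whose slope is at least $\mu$, choose one of least dimension. It satisfies the hypotheses, and the conclusion for it implies the conclusion for $W$. So we may assume that $W$ is \emph{stable}:
\begin{equation}\label{eqstable}
\mu(U)<\mu\quad\mbox{ for every module } U\subsetneq W.
\end{equation}
We use the notation of \S\ref{secshid} and put $\rho=\rk W$, so that $\mu=d/\rho$.

Let $V$ be the $\Q$-span of the coefficients of the series $\pi(w_1),\ldots,\pi(w_d)\in\R[[t]]$. It contains the coefficients of every element of $\pi(W)$, and it is non-zero because $\pi$ is injective on $W$. It has a basis made of integer combinations of the $\xi_l$, and the conclusion for this basis (with $\eps/2$) implies the conclusion for $\xi$. So we may also assume that $\xi_1,\ldots,\xi_n$ is a basis of $V$.

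We shall prove that \emph{the solutions of \eqref{eqsmall} span $\Q^n$}. This is enough: Eq.~\eqref{eqcramer} then gives $\|\xi\|\le n!\,X^{n-\mu+n\eps}$ for every $\eps>0$ and all large $X$, whence $n\ge\mu$.

Fix a real number $\eta$ with $0<\eta<1/d^2$. Let $M$ be a large integer, and put
$$
K=\lceil(\mu-\eta)M\rceil,\qquad J=\lfloor2\rho\eta M\rfloor.
$$
The symbol $o(1)$ refers to $M\to\infty$ with $\eta$ fixed. The constants $c_i$ depend on neither $\eta$ nor~$M$.

\subsection{Pad\'e-type approximants}

We look for a non-zero $R=\sum_iP_iw_i$ with $\ord_0R\ge K$, where
$$
P_i=M!\sum_{\nu=0}^Mp_{i,\nu}\frac{z^\nu}{\nu!},\qquad p_{i,\nu}\in\Z.
$$
Note that $P_i\in\Z[z]=\Z[t]$. The coordinates of $R$ are
\begin{equation}\label{eqcoord}
R_j=\sum_iP_i\,g_{i,j}=M!\sum_{k\ge0}\beta_{j,k}\frac{z^k}{k!},\qquad
\beta_{j,k}=\sum_{i}\sum_{\nu\le\min(k,M)}\binom k\nu g_{i,j}^{(k-\nu)}(0)\,p_{i,\nu}.
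\end{equation}
Number the $s_j$ so that the first $\rho$ columns of $G$ are linearly independent over $\Q((z))$. The other columns are combinations of these, with coefficients of order at least $-c_4$ for some integer $c_4\ge0$. The same relations hold between the $R_j$. It is therefore enough to impose
$$
\beta_{j,k}=0\qquad\mbox{for } 1\le j\le\rho \mbox{ and } 0\le k<K+c_4.
$$
These are $(d-\rho\eta)M+O(1)$ equations in $d(M+1)$ unknowns. By Definition~\ref{defE}, their coefficients become integers bounded by $M!^{o(1)}$ once denominators are cleared. The exponent in Siegel's lemma stays bounded as $M\to\infty$, so there is a non-zero solution with $|p_{i,\nu}|\le M!^{o(1)}$.

Let $H_k$ be the maximum of the $|g_{i,j}^{(\nu)}(0)|$ with $\nu\le k$. By Definition~\ref{defE}, it grows more slowly than any positive power of $k!$. For $|z|\le2$, Eq.~\eqref{eqcoord} gives
$$
|R_j(z)|\le M!^{1+o(1)}\sum_{k\ge K}\frac{4^kH_k}{k!}\le M!^{1+o(1)}\,K!^{-1+o(1)}.
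$$
Since $K!=M!^{\mu-\eta+o(1)}$, we have on this disk
\begin{equation}\label{eqsize}
|P_i(z)|\le M!^{1+o(1)}\quad\mbox{ and }\quad|R_j(z)|\le M!^{1-\mu+\eta+o(1)}.
\end{equation}
By Cauchy's inequalities on the circle $|z-1|=1$, the same bounds hold for all Taylor coefficients of $P_i$ and $R_j$ at $z=1$.

\subsection{Application of Shidlovskii's lemma}

Let $U$ be the module spanned by $R$ and its derivatives. Proposition~\ref{propshid} gives $K\rk U\le M\dim U+2c_1$. For large $M$ it follows that
$$
\mu(U)\ge\mu-\eta-\frac{2c_1}{M}>\mu-\frac1{d^2}.
$$
Both $\mu(U)$ and $\mu$ are fractions with denominator at most $d$, so $\mu(U)\ge\mu$. By \eqref{eqstable} we conclude that $U=W$. Thus $\bP$ is a square matrix with determinant $\Delta\ne0$, and Proposition~\ref{propshid} yields
\begin{equation}\label{eqord1}
\ord_1\Delta\le\deg\Delta-\ord_0\Delta\le dM-\rho K+2c_1\le\rho\eta M+2c_1.
\end{equation}

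Write $\pi(R)=\sum_{k\ge0}\ell_kt^k$. We claim that \emph{$\ell_0,\ldots,\ell_J$ span $V$ when $M$ is large.}

For a linear form $\lambda:V\to\Q$, let $\pi_\lambda:W\to\Q((t))$ be the map obtained by applying $\pi$, and then $\lambda$ to each coefficient. It is $\Q(z)$-linear and commutes with differentiation. Suppose that $\lambda$ vanishes at $\ell_0,\ldots,\ell_J$. Then $\ord_1\pi_\lambda(R)>J$, so all the series
$$
D^k\pi_\lambda(R)=\sum_{i=1}^dP_{k,i}\,\pi_\lambda(w_i)\qquad(0\le k<d)
$$
have order greater than $J$. Multiplying by the adjugate of $\bP$ and using \eqref{eqord1}, we obtain
$$
\ord_1\pi_\lambda(w_i)>J-\ord_1\Delta\ge\rho\eta M-2c_1-1\qquad(1\le i\le d).
$$
The right-hand side tends to infinity with $M$ and does not depend on $\lambda$. But $V$ is spanned by a fixed finite set of coefficients of the $\pi(w_i)$. Hence $\lambda=0$ when $M$ is large, which proves the claim.

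\subsection{End of the proof of Proposition~\ref{propforms}}

Write $\pi(w_i)=\sum_l\xi_l\,y_{i,l}$ with $y_{i,l}\in\Q[[t]]$. Each $y_{i,l}$ is of the form $\pi_\lambda(w_i)$. Its derivatives lie in the finite-dimensional space $\pi_\lambda(W)$, so it is holonomic. We apply Lemma~\ref{lemhol} to the $y_{i,l}$ and to the $s_j$, noting that $J^J=M!^{2\rho\eta+o(1)}$. For a suitable constant $c_5$ and all large $M$, the coefficients of index at most $J$ of all these series are bounded by $M!^{c_5\eta}$, and have a common denominator $\delta\le M!^{c_5\eta}$.

We now have two expressions for the same series:
$$
\sum_{k\ge0}\ell_kt^k=\sum_{l=1}^n\xi_l\sum_{i=1}^dP_i\,y_{i,l}=\sum_{j=1}^eR_j\,s_j.
$$
Let $k\le J$. The first expression shows that $\delta\ell_k=x_k\cdot\xi$ with $x_k\in\Z^n$. Using \eqref{eqsize}, we bound $x_k$ by means of the first expression and $\delta\ell_k$ by means of the second:
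$$
\|x_k\|\le M!^{1+2c_5\eta+o(1)},\qquad|x_k\cdot\xi|\le M!^{1-\mu+(2c_5+1)\eta+o(1)},
$$
uniformly in $k$. By the claim, $x_0,\ldots,x_J$ span $\Q^n$.

Given $\eps$, we choose $\eta$ so small that $(2c_5+1)\eta<\eps$. Given a large $X$, we define $M$ by $M!\le X<(M+1)!$, so that $M!=X^{1+o(1)}$. Then $x_0,\ldots,x_J$ satisfy \eqref{eqsmall}, and Proposition~\ref{propforms} is proved.\qed

\section{Proof of the main result}\label{secproof}

It remains to find modules that satisfy the hypotheses of Proposition~\ref{propforms} and have slope close to $n$. We build them from solutions of the adjoint system.

\subsection{The adjoint differential system}

Let $f\ne0$ be an $E$-function, and let $m$ be the dimension over $\Q(z)$ of the span of $f,f',f'',\ldots$. The column $F=\tra(f,f',\ldots,f^{(m-1)})$ satisfies $F'=AF$ for some $A\in M_m(\Q(z))$.

\begin{lem}\label{lemL}
There is a row $a=(a_1,\ldots,a_m)\in\Q((t))^m$ such that $a'=-aA$ and $aF=f(1)$. Consequently, $L=\sum_{i=1}^mf^{(i-1)}\otimes a_i$ satisfies
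$$
L'=0\quad\mbox{ and }\quad\pi(L)=f(1).
$$
\end{lem}

If $1$ is not a pole of $A$, one simply takes the solution with $a(1)=(1,0,\ldots,0)$. The following proof covers the singular case as well.

\begin{proof}
By Lemma~\ref{lemhol}, the $\Q$-span of the Taylor coefficients of $f$ at $1$ has a finite basis, which we write as a column $\theta=\tra(\theta_1,\ldots,\theta_v)$. Then $F=Y\theta$, where $Y$ is an $m\times v$ matrix with entries in $\Q[[t]]$. Identifying the coefficients of each $\theta_l$ in $F'=AF$ gives $Y'=AY$.

The columns of $Y$ are linearly independent over $\Q$, because the Taylor coefficients of its first row span $\Q^v$. Being solutions of one differential system, they are also linearly independent over $\Q((t))$. Indeed, differentiating a shortest relation, normalized to have one coefficient equal to 1, shows that its coefficients are constant. So $Y$ has rank $v$, and $v\le m$.

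On the other hand, take $S=\Q(z)$. The $f^{(i)}\otimes1$ span a module of dimension $m$ and rank $1$, on which $\pi$ is injective. Proposition~\ref{propforms}, applied to this module and to $\theta$, gives $v\ge m$. Hence $Y$ is square and invertible over $\Q((t))$.

Write $f(1)=\kappa\theta$ with a row $\kappa\in\Q^m$, and put $a=\kappa Y^{-1}$. Then $a'=-aA$ and $\pi(L)=aF=\kappa\theta=f(1)$. Finally,
$$
L'=\sum_{i,j}A_{i,j}f^{(j-1)}\otimes a_i-\sum_{i,j}f^{(j-1)}\otimes a_iA_{i,j}=0,
$$
since the tensor product is taken over $\Q(z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thlin}}

Write $\xi_l=f_l(1)$, where $f_1,\ldots,f_n$ are $E$-functions. Lemma~\ref{lemL} provides $L_1,\ldots,L_n$ with $L_l'=0$ and $\pi(L_l)=\xi_l$. Let $a_1,\ldots,a_k\in\Q((t))$ be the list of all the series given by these $n$ applications of the lemma. Each $a_i'$ is a $\Q(z)$-linear combination of $a_1,\ldots,a_k$. Therefore the $\Q(z)$-span $S_N$ of the monomials of degree at most $N$ in $a_1,\ldots,a_k$ is a module, and
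$$
1\le\dim S_N\le(N+1)^k.
$$
Let $0<\eps<1/n$. Since $\dim S_N$ does not grow exponentially, we can fix $N$ such that
$$
\frac{n\dim S_N}{\dim S_{N+1}}\ge n-\eps.
$$
Consider
$$
W=\{L_1y_1+\cdots+L_ny_n:\ y_1,\ldots,y_n\in S_N\}\subset\calE\otimes S_{N+1}.
$$
We have
$$
\Big(\sum_lL_ly_l\Big)'=\sum_lL_ly_l'\qquad\mbox{ and }\qquad\pi\Big(\sum_lL_ly_l\Big)=\sum_l\xi_ly_l.
$$
As the $\xi_l$ are linearly independent over $\Q$, the last sum vanishes only if all the $y_l$ do. So $W$ is a module of dimension $n\dim S_N$, and it satisfies the hypotheses of Proposition~\ref{propforms}. Its rank is at most $\dim S_{N+1}$, whence $\mu(W)\ge n-\eps>n-1$. Consequently, for all large $X$, the vectors $x\in\Z^n$ such that
$$
\|x\|\le X^{1+\eps}\quad\mbox{ and }\quad|x\cdot\xi|\le X^{1-n+2\eps}
$$
span $\Q^n$.

Let $h\in\Z^n\setminus\{0\}$. We complete $h$ to a basis of $\Q^n$ with $n-1$ of these vectors. Eq.~\eqref{eqcramer} gives
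$$
\frac{\|\xi\|}{n!}\le|h\cdot\xi|\,X^{(n-1)(1+\eps)}+\|h\|\,X^{-1+n\eps}.
$$
Take $X=(C\|h\|)^{1/(1-n\eps)}$, where $C\ge2\,n!/\|\xi\|$ is independent of $h$ and so large that the above applies to $X$. The last term is then at most half of the left-hand side, and we obtain
$$
|h\cdot\xi|\ge\frac{\|\xi\|}{2\,n!}\,\big(C\|h\|\big)^{-(n-1)(1+\eps)/(1-n\eps)}.
$$
The exponent tends to $-(n-1)$ as $\eps\to0$. This proves Theorem~\ref{thlin}, and with it Theorem~\ref{thmain}.\qed

\bigskip

\noindent Keywords: $E$-functions, irrationality exponent, linear independence measure, Shidlovskii's lemma, stable differential module.

\bigskip

\noindent MSC 2020: 11J82 (Primary), 11J91 (Secondary).

\end{document}
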